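\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfs}{\mathfrak{s}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfl}{\mathfrak{l}}
\newcommand{\mfsl}{\mathfrak{sl}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcJ}{\mathcal{J}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mbA}{\mathbf{A}}
\newcommand{\mbF}{\mathbf{F}}
\newcommand{\mbn}{\mathbf{n}}
\newcommand{\msV}{\mathsf{V}}
\newcommand{\al}{\alpha}
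\newcommand{\la}{\lambda}
\newcommand{\ot}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Yangians of non-symmetrizable Kac-Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a Yangian to every generalized Cartan matrix, symmetrizable or not, and represent it by vertex operators. From these operators we derive its PBW theorem and its Hilbert series.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Kac-Moody algebra $\mfg$ can be attached to any generalized Cartan matrix $\mbA=(a_{ij})_{i,j\in I}$. The usual definitions of its quantum deformations, however, involve an invariant symmetric form, which is available only when $\mbA$ is symmetrizable. Important parts of the classical theory survive without that form: S. Kumar and O. Mathieu extended the character formula (see \cite{Ku}), and H. Chen, Y. Su and Y. Yang \cite{CSY} have very recently extended the Gabber-Kac theorem \cite{GK}. On the quantum side, X. Fang \cite{Fa} studied Nichols algebras attached to non-symmetrizable matrices and the problem of specializing them. To our knowledge, all constructions of Kac-Moody Yangians, whether by generators and relations \cite{Dr,GNW,GRW} or through geometry \cite{YZ2,NW}, assume that $\mbA$ is symmetrizable.

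Our first goal is to remove this assumption. The idea is easiest to state under the condition
\begin{equation}\label{A-cond}
\min\{|a_{ij}|,|a_{ji}|\}\le 1\quad \forall\; i\ne j.
\end{equation}
If the spectral parameter at each vertex is measured in its own unit, then Drinfeld's exchange relation for $a_{ij}\neq 0$ becomes
\begin{equation}\label{intro-rel}
\tfrac{1}{a_{ij}}[x^\pm_{i,r+1},x^\pm_{js}]-\tfrac{1}{a_{ji}}[x^\pm_{ir},x^\pm_{j,s+1}]
=\pm\tfrac12\big(x^\pm_{ir}x^\pm_{js}+x^\pm_{js}x^\pm_{ir}\big),
\end{equation}
in which no symmetrizer appears. When $\mbA$ is not symmetrizable, the spectral parameter comes back dilated from a trip around some cycle of the Dynkin diagram. Translation symmetry is lost, and the current algebra must be replaced by a twisted form $\mfs$ of it. It is then far from clear that the relations are consistent. We show that they are, and we extend the construction to all generalized Cartan matrices by presenting $\mbA$ as the matrix of a quiver $\Gamma$ with weighted arrows. The resulting Yangian $Y(\Gamma)$ (Definition \ref{D:Y}) has an explicit vertex representation (Theorem \ref{T:vertex}).

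Our second goal is the Poincar\'e-Birkhoff-Witt Theorem for these algebras (Theorem \ref{T:PBW}). For every $\Gamma$, we prove that $\gr Y(\Gamma)$ is the enveloping algebra of $\mfs$ modulo its torsion, and that $Y(\Gamma)$ contains $U(\mfg)$. We also compute the Hilbert series in closed form (Corollary \ref{C:Hilb}) and classify the integrable irreducible highest weight modules by Drinfeld polynomials (Corollary \ref{C:int}). If, for all $i,j$, one of $a_{ij},a_{ji}$ divides the other, then $\Gamma$ can be chosen so that there is no torsion and $Y(\Gamma)$ is defined by relations of Drinfeld-Serre type alone. The earlier PBW theorems known to us concern finite type \cite{Le,FT} and affine type \cite{Gu,GRW,YZ1}. The statement conjectured by N. Guay, V. Regelskis and C. Wendlandt in \cite[\S 2.2]{GRW} is the special case of Theorem \ref{T:PBW} in which $\mbA$ is symmetrizable and satisfies \eqref{A-cond}. The plan of reaching a PBW theorem through vertex operators is theirs.

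Two limitations should be noted. When \eqref{A-cond} fails, the quiver $\Gamma$ involves choices. In addition, we do not construct a coproduct on $Y(\Gamma)$.

Section \ref{S:Y} defines $Y(\Gamma)$ and $\mfs$. The higher relations of $Y(\Gamma)$ are specified by duality with the wheel conditions of B. Feigin and A. Odesskii, as was done for quantum loop algebras by B. Enriquez \cite{En} and A. Negu\c{t} \cite{Ne}.

Section \ref{S:V} constructs the vertex representation. Each generator acts by an infinite, locally finite sum of operators modelled on those of \cite{FrKa,Io,GRW}. In the classical limit, this amounts to unfolding $\mbA$ into an infinite symmetric matrix, a device also used in \cite{CSY}.

Section \ref{S:s} is devoted to $\mfs$. We determine the dual of its vacuum module by the specialization method of B. Feigin and A. Stoyanovsky \cite{FS}. For symmetric matrices, related computations appear in \cite{DM,JN,MW}, and the resulting series is that of J. Hua \cite{Hua}. A depth estimate then shows that the positive part of $\mfs$, taken modulo torsion, has no defining relations involving three or more vertices (Theorem \ref{T:H2}). This is the step which controls the cycles of the diagram.

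The PBW theorem is proved in Section \ref{S:PBW}. Two general lemmas on enveloping algebras are collected in Appendix \ref{app}.

\section{The Yangian of a weighted quiver}\label{S:Y}

Let $\mbA=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix, with $I$ finite. We denote by $\mfg$ the complex Lie algebra generated by $\{x_i^\pm,h_i\}_{i\in I}$ subject to the Chevalley and Serre relations of $\mbA$. Let $Q=\bigoplus_i\Z\al_i$ be the root lattice and $Q_+$ its positive cone. For $\al=\sum_i\al(i)\al_i\in Q_+$, set $|\al|=\sum_i\al(i)$; the \emph{support} of $\al$ is $\{i:\al(i)\ne0\}$. The symbol $\Res_z$ extracts the coefficient of $z^{-1}$.

\subsection{Weighted quivers}

\begin{definition}
A weighted quiver $\Gamma$ is a finite quiver on $I$ without loops, in which all arrows between two given vertices point the same way, and each arrow $e$ carries a weight $m_e\in\Z_{>0}$ and a parameter $c_e\in\C$. We require that $c_e-c_{e'}\notin\Z$ for distinct parallel arrows $e,e'$. The matrix of $\Gamma$ is given by $a_{ii}=2$ and
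\[
a_{ij}=-\sum_{e:i\to j}m_e-\#\{e:j\to i\}\quad\forall\; i\ne j.
\]
We call $\Gamma$ uniform if parallel arrows have equal weights.
\end{definition}

Every $\mbA$ arises in this way: for each pair $\{i,j\}$, ordered so that $|a_{ji}|\le|a_{ij}|$, draw $|a_{ji}|$ arrows $i\to j$ whose weights add up to $|a_{ij}|$. The quiver can be taken uniform if one of $a_{ij},a_{ji}$ always divides the other. Under \eqref{A-cond} there are no parallel arrows, and the canonical choice is $c_e=0$.

Fix $\Gamma$ with matrix $\mbA$. Set $\ell_e(z,w)=z-m_ew-c_e$ and, for $i\neq j$,
\begin{equation}\label{zeta}
\begin{gathered}
\zeta_{ii}(z,w)=\frac{z-w-1}{z-w},\\
\zeta_{ij}(z,w)=\prod_{e:i\to j}\big(\ell_e(z,w)+\tfrac{m_e}2\big)\prod_{e:j\to i}\big(\ell_e(w,z)-\tfrac{m_e}2\big).
\end{gathered}
\end{equation}
Let $d_{ij}(z,w)=d_{ji}(w,z)$ be the top homogeneous component of $\zeta_{ij}(z,w)$, so that $d_{ii}=1$. Put $g_{ij}(z,w)=\zeta_{ji}(w,z)/\zeta_{ij}(z,w)$. Then
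\begin{equation}\label{g-exp}
g_{ij}(u,w)=1+\sum_{r\ge0}\big(a_{ij}^{(r)}w^r+\text{lower powers of }w\big)u^{-r-1},
\end{equation}
where $a_{ii}^{(r)}=2$ and $a_{ij}^{(r)}=-\sum_{e:i\to j}m_e^{r+1}-\sum_{e:j\to i}m_e^{-r}$ for $i\ne j$.

\subsection{Definition of the Yangian}

Given symbols $x^\pm_{ir},h_{ir}$ with $i\in I$ and $r\ge0$, we write $\psi_i(u)=1+\sum_rh_{ir}u^{-r-1}$, and we define $x_i^\pm[p]$, linearly in $p\in\C[z]$, by $x_i^\pm[z^r]=x^\pm_{ir}$. Let $\wt Y$ be the algebra generated by these symbols subject to
\begin{gather}
[h_{ir},h_{js}]=0,\qquad \psi_i(u)\,x_j^\pm[p]=x_j^\pm\big[g_{ij}(u,\cdot)^{\pm1}p\big]\,\psi_i(u),\label{Y:hx}\\
\big[x_i^+[p],x_j^-[q]\big]=\delta_{ij}\Res_z p(z)q(z)\psi_i(z).\label{Y:xx}
\end{gather}
We filter $\wt Y$ and its quotients by giving $x^\pm_{ir}$ and $h_{ir}$ degree $r$, and denote the filtration by $\{\mbF_k\}_{k\ge0}$.

Let $\mcA^\pm$ be the free algebra on the $x_{ir}^\pm$, and let $\mcH=\C[h_{ir}]_{i,r}$. Multiplication is an isomorphism of filtered spaces
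\begin{equation}\label{tri-free}
\mcA^-\ot\mcH\ot\mcA^+\cong\wt Y.
\end{equation}
Indeed, the relations straighten any monomial without raising its degree, and the diamond lemma \cite{Be} applies. The overlaps $hhx^-$ and $x^+hh$ resolve because multiplications by the $g_{ij}$ commute. The overlap $x^+hx^-$ resolves because the right-hand side of \eqref{Y:xx} depends only on $pq$.

To $\al\in Q_+$ we attach $\al(i)$ variables of \emph{colour} $i$, for each $i\in I$. Let $\Lambda_\al$ be the ring of polynomials in these variables which are symmetric in each colour, and let $\sigma\in\Lambda_\al$ be the product of all the variables. Define $x^\pm_{i_1}\cdots x^\pm_{i_n}[P]$, linearly in $P\in\C[z_1,\dots,z_n]$, so that $z_1^{r_1}\cdots z_n^{r_n}$ gives $x^\pm_{i_1r_1}\cdots x^\pm_{i_nr_n}$. Here $z_k$ has colour $i_k$. The component $\mcA^\pm_\al$ of weight $\pm\al$ thereby becomes a finitely generated $\Lambda_\al$-module.

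\begin{definition}\label{D:wheel}
Let $e:i\to j$ be an arrow of weight $m$. A wheel for $e$ is a cyclic sequence of variables of one of the following two forms, where the $z$'s have colour $i$ and the $w$'s have colour $j$:
\begin{align}
&(z_0,\dots,z_m,w)&&\text{with }\; z_k=mw+c_e+\tfrac m2-k,\label{W1}\\
&(w_1,w_2,z)&&\text{with }\; w_1=w_2+1,\quad z=mw_2+c_e+\tfrac m2.\label{W2}
\end{align}
We denote by $\mcW_\al\subset\Lambda_\al$ the ideal of polynomials vanishing on all wheels, and set $\mcW=\bigoplus_\al\mcW_\al$ and $\mcW[\sigma^{-1}]=\bigoplus_\al\mcW_\al[\sigma^{-1}]$.
\end{definition}

We omit the indices of $\zeta$ and $d$ when they are the colours of the arguments. Observe that $\zeta$ vanishes on every pair of consecutive terms of a wheel. The shuffle product is
\[
G*G'=\sum_{S\sqcup S'}G(z_S)G'(z_{S'})\prod_{k\in S,\,l\in S'}\zeta(z_k,z_l),
\]
summed over all ways of distributing the variables between the two factors.

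\begin{lemma}\label{L:shuffle}
$\mcW[\sigma^{-1}]$ is closed under $*$.
\end{lemma}
\begin{proof}
The simple poles on the diagonals cancel by symmetry. If a wheel lies in $S$ or in $S'$, then $G$ or $G'$ vanishes on it. Otherwise some term of the wheel lying in $S$ is followed by one lying in $S'$, and a factor $\zeta$ vanishes.
\end{proof}

We pair $\mcA^+_\al$ with $\mcW_\al[\sigma^{-1}]$ by
\begin{equation}\label{pair}
\big\langle x^+_{i_1}\cdots x^+_{i_n}[P],G\big\rangle=\Res_{z_1}\cdots\Res_{z_n}\frac{P\,G}{\prod_{k<l}\zeta(z_k,z_l)},
\end{equation}
where each $\zeta(z_k,z_l)^{-1}$ is expanded in powers of $z_l^{-1}$. For $\mcA^-$ we use the same formula with $\zeta(z_l,z_k)$ in place of $\zeta(z_k,z_l)$. This change negates the shifts $1$ and $m_e/2$ in \eqref{zeta} and reverses the cyclic order of each wheel. All arguments concerning $\mcA^+$ carry over under it, so we only write out the positive case.

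\begin{definition}\label{D:Y}
Let $\mcI^\pm\subset\mcA^\pm$ be the annihilator of $\mcW[\sigma^{-1}]$. The Yangian $Y(\Gamma)$ is the quotient of $\wt Y$ by the ideal generated by $\mcI^+$ and $\mcI^-$.
\end{definition}

\begin{proposition}\label{P:tri}
$\mcI^\pm$ is a two-sided ideal of $\mcA^\pm$, and multiplication is an isomorphism of filtered spaces
$(\mcA^-/\mcI^-)\ot\mcH\ot(\mcA^+/\mcI^+)\cong Y(\Gamma)$.
\end{proposition}
\begin{proof}
Let $y\in\mcI^+$ and $G\in\mcW[\sigma^{-1}]$. In $\langle x_i^+[p]y,G\rangle$ or $\langle yx_i^+[p],G\rangle$, take first the residue in the variable of $x_i^+[p]$. This leaves a sum of coefficients of $G$ in that variable, multiplied by symmetric Laurent polynomials in the others. For degree reasons, only finitely many terms contribute to the pairing with $y$. They lie in $\mcW[\sigma^{-1}]$, so $\mcI^+$ is an ideal. As each $\mcI_\al^+$ is a $\Lambda_\al$-module, \eqref{Y:hx} gives $\mcH\mcI^+=\mcI^+\mcH$.

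Now let $\chi$ be a character of $\mcH$ for which all the $\chi(\psi_i)$ are Laurent polynomials. Such characters separate the points of $\mcH$. Compute $[y,x_i^-[q]]\in\mcH\ot\mcA^+$ by \eqref{Y:xx}. Moving $\psi_i(z_k)$ from position $k$ to the left produces the factor $\prod_{l<k}\zeta(z_k,z_l)/\zeta(z_l,z_k)$, expanded in $z_k^{-1}$. Therefore
\[
\big\langle(\chi\ot\mathrm{id})[y,x_i^-[q]],\,G\big\rangle=\big\langle y,\,(q\chi(\psi_i))*G\big\rangle,
\]
which vanishes by Lemma \ref{L:shuffle}. Hence $[\mcI^+,x_i^-[q]]\subset\mcH\mcI^+$, and $\mcI^+$ generates the ideal $\mcA^-\mcH\mcI^+$ of $\wt Y$. Likewise, $\mcI^-$ generates $\mcI^-\mcH\mcA^+$. The assertion now follows from \eqref{tri-free}.
\end{proof}

By the \emph{Drinfeld-Serre relations} we mean the following. In the first two, $P$ is any polynomial, divisible by $z_1-z_2$ if $i=j$. In the last, $i\ne j$ and $n=1-a_{ij}$.
\begin{gather}
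x_i^+x_j^+\big[\zeta_{ij}(z_1,z_2)P(z_1,z_2)\big]=x_j^+x_i^+\big[\zeta_{ji}(z_1,z_2)P(z_2,z_1)\big],\label{DS+}\\
x_i^-x_j^-\big[\zeta_{ji}(z_2,z_1)P(z_1,z_2)\big]=x_j^-x_i^-\big[\zeta_{ij}(z_2,z_1)P(z_2,z_1)\big],\label{DS-}\\
\sum_{\pi\in S_n}\ad(x^\pm_{ir_{\pi(1)}})\cdots\ad(x^\pm_{ir_{\pi(n)}})(x^\pm_{js})=0.\label{DS:serre}
\end{gather}
It is immediate from \eqref{pair} that \eqref{DS+} and \eqref{DS-} hold in $Y(\Gamma)$. We shall prove \eqref{DS:serre} in Theorem \ref{T:PBW}.

\begin{remark}\label{R:sym}
Assume \eqref{A-cond} and take $c_e=0$. For $a_{ij}\neq0$, the relations \eqref{DS+} and \eqref{DS-} then read as \eqref{intro-rel}. If $\mbA$ is symmetrizable and $d_i=\frac12(\al_i,\al_i)$, then \eqref{Y:hx}, \eqref{Y:xx} and \eqref{DS+}--\eqref{DS:serre}, written in the generators $d_i^{r+1/2}x^\pm_{ir}$ and $d_i^{r+1}h_{ir}$, are the relations of \cite[Def.\ 2.1]{GRW} at $\hbar=1$.
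\end{remark}

\subsection{The classical limit}

\begin{definition}\label{D:s}
Let $\mfs$ be the Lie algebra generated by $\{X^\pm_{ir},H_{ir}\}_{i\in I,r\ge0}$ subject to
\begin{gather}
[H_{ir},H_{js}]=0,\quad [H_{ir},X^\pm_{js}]=\pm a_{ij}^{(r)}X^\pm_{j,r+s},\quad [X^+_{ir},X^-_{js}]=\delta_{ij}H_{i,r+s},\label{s:1}\\
[X_i^\pm,X_j^\pm][d_{ij}P]=0\quad\forall\;P\in\C[z,w],\label{s:2}\\
\ad(X^\pm_{ir_1})\cdots\ad(X^\pm_{ir_n})(X^\pm_{js})=0\quad\text{for } i\ne j\text{ and }n=1-a_{ij},\label{s:3}
\end{gather}
where $[X_i^\pm,X_j^\pm][z^rw^s]=[X^\pm_{ir},X^\pm_{js}]$.
\end{definition}

The Lie algebra $\mfs$ is graded by $Q\times\Z_{\ge0}$, and its part of degree zero is $\mfg$. It is spanned by the $H_{ir}$ and the subalgebras $\mfs^\pm$ generated by the $X^\pm_{ir}$. If $\Gamma$ is uniform, then $a_{ij}^{(r)}=a_{ij}(a_{ij}/a_{ji})^r$ whenever $a_{ij}\ne0$. The factors $(a_{ij}/a_{ji})^r$ can be removed by rescaling the generators precisely when $\mbA$ is symmetrizable.

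For $i\in I$ and $k\ge1$, the assignment $X^\pm_{jr}\mapsto\pm\delta_{ij}X^\pm_{j,r+k}$, $H_{jr}\mapsto0$ defines a derivation of $\mfs$. The corresponding derivation of $\mcA^+$ is multiplication by the $k$-th power sum of the variables of colour $i$. It follows that $U(\mfs^\pm)_{\pm\al}$ and $\mfs^\pm_{\pm\al}$ inherit from $\mcA^\pm_\al$ the structure of finitely generated $\Lambda_\al$-modules. Multiplication by $\sigma$ is a Lie algebra endomorphism of $\mfs^\pm$, sending $X^\pm_{ir}$ to $X^\pm_{i,r+1}$.

\begin{definition}
The torsion of $\mfs$ is $\tau=\tau^-\oplus\tau^+$, where $\tau^\pm\subset\mfs^\pm$ consists of the elements killed by a power of $\sigma$.
\end{definition}

\section{Vertex representations}\label{S:V}

\subsection{The \texorpdfstring{$Y(\Gamma)$-module $\mcV$}{Y-module V}}

Let $\mcG$ be the multiplicative group of families $f=(f_{kn})_{k\in I,n\ge1}$ of series $f_{kn}\in u^{\Z}(1+u^{-1}\C[\![u^{-1}]\!])$, almost all equal to $1$. A \emph{block} of $\mcG$ consists of all $f$ which equal $1$ outside a given finite set of indices and whose components have given degrees. Let $\mcV$ be the space of functions $\varphi:\mcG\to\C$ whose restriction to each block is a polynomial in finitely many coefficients. It plays the role of the tensor product of a Fock space with the group algebra of a lattice.

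The \emph{string} $S_{kn}(t)\in\mcG$ is the element whose only non-trivial component is $f_{kn}=u-t$; we set $S_{k0}(t)=1$. One should picture $n$ points of colour $k$ at unit distance, with top $t$ and bottom $t'=t-n+1$. We call a pair $(i,a)\in I\times\Z_{>0}$ a \emph{row}, and put
\[
T^+_{ia}(z)=\frac{S_{i,a-1}(z-1)}{S_{ia}(z)},\qquad T^-_{ia}(z)=\frac{S_{ia}(z+a-1)}{S_{i,a-1}(z+a-1)}.
\]
Thus $T^+$ removes the point $z$ from the top of a string, while $T^-$ adds it at the bottom.

Define $M^+_{ia}(S_{kn}(t);z)$ and $M^-_{ia}(S_{kn}(t);z)$ to be the products of the following factors.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{ll|c|c}
&&M^+&M^-\\ \hline
\text{(a)}&k=i,\ n\ge a&\big((z-t)(z-t-1)\big)^{-1}&(z-t')(z-t'+1)\\
\text{(b)}&e:i\to k,\ m_en\ge a&\ell_e(z,t)-\frac{m_e}2&\big(\ell_e(z,t')+\frac{m_e}2\big)^{-1}\\
\text{(c)}&e:k\to i,\ s&\ell_e(t-s,z)+\frac{m_e}2&\big(\ell_e(t'+s,z)-\frac{m_e}2\big)^{-1}
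\end{array}
\]
In (b) there is one factor for each such arrow. In (c) there is one for each such arrow and each integer $s$ with $0\le s<\min\{m_e,\,n-m_e(a-1)\}$. Replacing each linear form $\la z+\mu-\nu t$ by $\nu^{\deg f_{kn}}f_{kn}((\la z+\mu)/\nu)$ and multiplying over $(k,n)$, we obtain homomorphisms
\[
M^\pm_{ia}(\,\cdot\,;z):\mcG\to\C(\!(z^{-1})\!)^\times .
\]
A multiplicative identity among these homomorphisms holds as soon as it holds on strings.

\begin{theorem}\label{T:vertex}
The following formulas define a representation of $Y(\Gamma)$ on $\mcV$:
\begin{align}
(x_i^\pm[p]\varphi)(f)&=\sum_{a\ge1}\Res_z\,p(z)\,M^\pm_{ia}(f;z)\,\varphi\big(f\,T^\pm_{ia}(z)\big),\label{V:x}\\
(\psi_i(u)\varphi)(f)&=M^+_{i1}(f;u)\,M^-_{i1}(f;u)\,\varphi(f).\label{V:psi}
\end{align}
\end{theorem}

The sum in \eqref{V:x} is finite on each block. Indeed, $\varphi(fT^\pm_{ia}(z))$ is a polynomial in $z$, and $M^\pm_{ia}(f;z)=1$ for large $a$.

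The proof requires two lemmas. Define $\beta_{ia,jb}(z,w)=\beta_{jb,ia}(w,z)$ by
\[
\beta_{ia,ib}(z,w)=\begin{cases}\zeta_{ii}(z,w)&a<b,\\ (z-w)^2-1&a=b,\\ \zeta_{ii}(w,z)&a>b,\end{cases}
\]
and, for $i\ne j$ with no arrow $j\to i$,
\[
\beta_{ia,jb}(z,w)=\prod_{e:i\to j}\begin{cases}\ell_e(z,w)+\frac{m_e}2&\lceil a/m_e\rceil<b,\\ 1&\lceil a/m_e\rceil=b,\\ \ell_e(z,w)-\frac{m_e}2&\lceil a/m_e\rceil>b.\end{cases}
\]

\begin{lemma}\label{L:contr}
\leavevmode
\begin{enumerate}
\item $M^+_{jb}(T^+_{ia}(z);w)=\beta_{ia,jb}(z,w)/\zeta_{ij}(z,w)$. The same holds for $M^-_{jb}(T^-_{ia}(z);w)$ after negating the shifts $1$ and $m_e/2$ in $\beta$ and $\zeta$.
\item $M^-_{jb}(T^+_{ia}(z);w)=M^+_{ia}(T^-_{jb}(w);z)$ as rational functions. This function is a polynomial unless $(i,a)=(j,b)$, in which case it equals
\[\frac1{w-z+a-1}-\frac1{w-z+a}.\]
\item $M^+_{i1}(S;z)M^-_{i1}(S;z)=\prod_{s=0}^{n-1}g_{ik}(z,t-s)$ for $S=S_{kn}(t)$.
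\item $M^+_{ia}(f;z)M^-_{ia}(f;z-a)=M^+_{i,a+1}(f;z)M^-_{i,a+1}(f;z-a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat one arrow at a time and write $m=m_e$.

(1) For $i=j$, rule (a) gives $1$, $(w-z)(w-z-1)$ or $\frac{w-z-1}{w-z+1}$ according as $a<b$, $a=b$ or $a>b$. For $e:i\to j$, put $L=\ell_e(z,w)+\frac m2$. According as $\lceil a/m\rceil$ is less than, equal to or greater than $b$, the arrow contributes
\[
1,\ \ \tfrac1L,\ \ \tfrac{L-m}{L}\ \text{ to }M^+_{jb}(T^+_{ia}(z);w),\qquad
\tfrac{L}{L-m},\ \ \tfrac1{L-m},\ \ 1\ \text{ to }M^+_{ia}(T^+_{jb}(w);z).
\]
For the negative operators, the first list becomes $1$, $(w-z)(w-z+1)$, $\frac{w-z+1}{w-z-1}$, while $L$ and $L-m$ are interchanged in the other two.

(2) The two strings in $T^+$ have the same bottom, and those in $T^-$ have the same top. Hence a factor survives only if it occurs for the longer string and not for the shorter one. In rule (a), this happens when $(i,a)=(j,b)$, and both sides equal $((w-z+a-1)(w-z+a))^{-1}$. An arrow $e:i\to j$ contributes $\ell_e(z,w)-mb+\frac m2$ to both sides if $\lceil a/m\rceil=b$. An arrow $e:j\to i$ contributes $\ell_e(w,z)+ma-\frac m2$ to both sides if $\lceil b/m\rceil=a$. There are no other contributions.

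(3) In each of the cases (a), (b), (c), the product on the right telescopes to the product on the left.

(4) Take $f=S_{kn}(t)$ and divide the left-hand side by the right-hand side. Rule (a) contributes only if $n=a$, and rule (b) only if $mn=a$. In both cases the factors of $M^+$ and $M^-$ cancel. For rule (c), put $L=\ell_e(t,z)+\frac m2$ and $n'=n-m(a-1)$. The contribution is the product of $(L-s)/(L-(n'-1-s))$ over $\max\{0,n'-m\}\le s<\min\{m,n'\}$. This range is stable under $s\mapsto n'-1-s$, so the product is $1$.
\end{proof}

Let $\mbn=(n_{ia})$ be a family of non-negative integers with $\sum_an_{ia}=\al(i)$. Let $P$ be a Laurent polynomial having $n_{ia}$ variables in row $(i,a)$, and symmetric in each row. Define the \emph{correlation function}
\begin{equation}\label{G-corr}
G_{\mbn,P}=\sum_\nu P\cdot\prod_{k<l}\beta_{\nu_k,\nu_l}(z_k,z_l).
\end{equation}
Here $\nu$ runs over all ways of placing each variable $z_k$ in a row $\nu_k$ of its colour, with $n_{ia}$ variables in row $(i,a)$, and $P$ is evaluated accordingly.

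\begin{lemma}\label{L:corr}
$G_{\mbn,P}$ belongs to $\mcW_\al[\sigma^{-1}]$, and to $\mcW_\al$ if $P$ is a polynomial.
\end{lemma}
\begin{proof}
The poles on the diagonals cancel by symmetry. Suppose that a term of \eqref{G-corr} does not vanish on some wheel, and write $a(z)$ for the number of the row containing a variable $z$. The formulas for $\beta$ force, in the cases \eqref{W1} and \eqref{W2} respectively,
\begin{gather*}
a(z_0)>\dots>a(z_m)\quad\text{and}\quad \lceil a(z_m)/m\rceil\ge a(w)\ge\lceil a(z_0)/m\rceil,\\
a(w_1)>a(w_2)\ge\lceil a(z)/m\rceil\ge a(w_1).
\end{gather*}
Both are impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:vertex}]
By Lemma \ref{L:contr}(3), the multiplier in \eqref{V:psi} lies in $1+u^{-1}\C[\![u^{-1}]\!]$ and takes the value $g_{ij}(u,z)^{\mp1}$ on $T^\pm_{ja}(z)$. This gives \eqref{Y:hx}.

Iterating \eqref{V:x}, we find that $(x^{\epsilon_1}_{i_1}[p_1]\cdots x^{\epsilon_n}_{i_n}[p_n]\varphi)(f)$ equals
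\begin{equation}\label{iter}
\sum_{a_1,\dots,a_n}\Res\ \prod_kp_k(z_k)M_k(f;z_k)\prod_{k<l}M_l(T_k(z_k);z_l)\ \varphi\Big(f\prod_kT_k(z_k)\Big).
\end{equation}
Here $M_k=M^{\epsilon_k}_{i_ka_k}$, $T_k=T^{\epsilon_k}_{i_ka_k}$, the factor $M_l(T_k(z_k);z_l)$ is expanded in $z_l^{-1}$, and only finitely many terms are nonzero.

By Lemma \ref{L:contr}(2), only pairs of equal rows contribute to $[x_i^+[p],x_j^-[q]]$. In particular, this bracket vanishes for $i\ne j$. The difference of the two expansions of $(w-z+c)^{-1}$ is the formal delta function which substitutes $z-c$ for $w$. Using Lemma \ref{L:contr}(4), we conclude that
\[
\big([x_i^+[p],x_i^-[q]]\varphi\big)(f)=\sum_{a\ge1}(R_a-R_{a+1}),
\]
where
\[
R_a=\Res_z\,p(z)q(z-a+1)M^+_{ia}(f;z)M^-_{ia}(f;z-a+1)\,\varphi\Big(f\,\frac{S_{i,a-1}(z-1)}{S_{i,a-1}(z)}\Big).
\]
Since $R_a=0$ for large $a$, the sum is $R_1$. This is \eqref{Y:xx}.

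It remains to see that $\mcI^\pm$ acts by zero. Let $y\in\mcA^+_\al$, and group the terms of \eqref{iter} by the number $n_{ia}$ of times each row occurs. Lemma \ref{L:contr}(1) gives
\begin{equation}\label{y-phi}
(y\varphi)(f)=\sum_\mbn\langle y,G_{\mbn,P_\mbn}\rangle,\qquad P_\mbn=\prod_kM_k(f;z_k)\,\varphi\Big(f\prod_kT_k(z_k)\Big).
\end{equation}
The homogeneous components of $P_\mbn$ are Laurent polynomials symmetric in each row, and only finitely many of them contribute. By Lemma \ref{L:corr}, the sum vanishes for $y\in\mcI^+$.
\end{proof}

\subsection{The \texorpdfstring{$\mfs$-module $\mcV$}{s-module V}}

Multiply by a parameter $\hbar$ all constant terms in the linear forms defining $M^\pm_{ia}$ and in the arguments of the strings defining $T^\pm_{ia}$. The operators \eqref{V:x} and \eqref{V:psi} then depend polynomially on $\hbar$ on each block, and $\psi_i(u)\equiv1$ modulo $\hbar$. Let $X^\pm_{ir}$ and $\sum_rH_{ir}u^{-r-1}$ be the values of $x^\pm_{ir}$ and $\hbar^{-1}(\psi_i(u)-1)$ at $\hbar=0$.

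At $\hbar=0$, the element $T^\pm_{ia}(z)$ multiplies $\tilde f_{ia}=\prod_{n\ge a}f_{in}$ by $(u-z)^{\mp1}$ and fixes the other $\tilde f_{jb}$. Both functions of Lemma \ref{L:contr}(1) become $\gamma_{ia,jb}(z,w)=\gamma_{jb,ia}(w,z)$, where
\[
\gamma_{ia,ib}=(z-w)^{2\delta_{ab}},\qquad \gamma_{ia,jb}=\prod_{e:i\to j,\ \lceil a/m_e\rceil=b}(z-m_ew)^{-1}
\]
for $i\neq j$ with no arrow $j\to i$.

\begin{proposition}\label{P:cl}
The operators $X^\pm_{ir},H_{ir}$ define a representation of $\mfs$ on $\mcV$.
\end{proposition}
\begin{proof}
With $\hbar$ inserted, the proof of Theorem \ref{T:vertex} gives \eqref{Y:hx} for the homogenized $g_{ij}$, and \eqref{Y:xx} with a factor $\hbar^{-1}$ on the right. By \eqref{g-exp}, these become \eqref{s:1} at $\hbar=0$. The relation \eqref{s:2} follows from \eqref{iter}, since $d_{ij}\gamma_{ia,jb}$ is a polynomial.

For \eqref{s:3}, fix a row $(j,b)$ and set $\theta_a(z,w)=\gamma_{ia,jb}(z,w)^{-1}$. The degrees of these polynomials add up to $-a_{ij}$. Let $\Delta_a$ be the difference of the two expansions of $\theta_a^{-1}$, so that $\theta_a\Delta_a=0$. By \eqref{iter}, the term of \eqref{s:3} with rows $(i,a_1),\dots,(i,a_n),(j,b)$ is the residue of a multiple of
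\[
\prod_{k<l,\ a_k=a_l}(z_k-z_l)^2\ \prod_k\Delta_{a_k}(z_k,w).
\]
As $n=1-a_{ij}$, some row $(i,a)$ occurs more than $\deg\theta_a$ times. The Vandermonde determinant of its variables then lies in the ideal generated by the corresponding $\theta_a(z_k,w)$, because $\C[z,w]/(\theta_a)$ is free of rank $\deg\theta_a$ over $\C[w]$. Hence the term vanishes.
\end{proof}

\section{The Lie algebra \texorpdfstring{$\mfs$}{s} and its vacuum module}\label{S:s}

In this section we write $X_{ir}=X_{ir}^+$. Consider the Lie algebras
\[
\mfn=\mfs^+/\tau^+\ \subset\ \mfl=\bigoplus_\al\mfs^+_\al[\sigma^{-1}].
\]
The map $\sigma$ is an automorphism of $\mfl$, and $U(\mfl)_\al=U(\mfs^+)_\al[\sigma^{-1}]$. The Lie algebra $\mfl$ is generated by the coefficients of the series $X_i(z)=\sum_{r\in\Z}X_{ir}z^{-r-1}$, where $X_{ir}=\sigma^rX_{i0}$. By \eqref{s:2},
\begin{equation}\label{local}
d_{ij}(z,w)[X_i(z),X_j(w)]=0.
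\end{equation}
The \emph{vacuum module} is the right $\mfl$-module $\msV=U(\mfl)/\mfn U(\mfl)$, with generator $\mathbf 1$.

\subsection{The dual of the vacuum module}

For $i\ne j$, set
\[
D_{ij}(z,w)=\prod_{e:i\to j}(z-m_ew)^{m_e}\prod_{e:j\to i}(z-w/m_e).
\]

\begin{definition}\label{D:J}
Let $\mcJ_\al$ be the space of rational functions $F\in\Lambda_\al/\prod_{k<l}d(z_k,z_l)$ with the following property. Whenever some of the variables of one colour $i$ are set equal to $y$, the function $F\cdot\prod_{j\ne i}\prod_{w\text{ of colour }j}D_{ij}(y,w)$ is a polynomial in $y$.
\end{definition}

For $F\in\mcJ_\al[\sigma^{-1}]$ and a Laurent polynomial $P$, put
\begin{equation}\label{pair0}
\langle X_{i_1}\cdots X_{i_n}[P],F\rangle_0=\Res_{z_1}\cdots\Res_{z_n}PF,
\end{equation}
expanding in the domain $|z_1|\ll\dots\ll|z_n|$. We use the same notation for words in $\mcA^+$. Let $F_{\mbn,P}$ be defined by \eqref{G-corr} with $\gamma$ in place of $\beta$.

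Let $\la=(\la_i)_{i\in I}$ be a family of partitions $\la_i=(\la_{i1}\ge\la_{i2}\ge\cdots)$ with $|\la_i|=\al(i)$. Introduce one variable $y_{is}$ for each part $\la_{is}$. Let $\Lambda_\la\subset\C[y_{is}]$ be the ring of invariants under permutations of equal parts of the same colour. Set
\[
\Omega_\la=\prod_i\prod_{s<t}(y_{is}-y_{it})^{2\la_{it}}\prod_{e:i\to j}\prod_{s,t}(y_{is}-m_ey_{jt})^{-\min\{\la_{is},\,m_e\la_{jt}\}}.
\]
The specialization $\pi_\la$ splits the variables of each colour $i$ into clusters of sizes $\la_{is}$, and sets those in the $s$-th cluster equal to $y_{is}$. Through it, $\Lambda_\la$ is a finitely generated $\Lambda_\al$-module.

\begin{theorem}\label{T:dual}
The pairing \eqref{pair0} identifies $\mcJ_\al$ with the graded dual $\msV_\al^*$. This space is spanned by the $F_{\mbn,P}$ with $P$ a polynomial. It has a finite filtration by graded $\Lambda_\al$-submodules whose successive quotients are the modules $\Omega_\la\Lambda_\la$, one for each $\la$.
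\end{theorem}

\begin{proof}
\textit{Step 1: every element of $\msV_\al^*$ is given by a function in $\mcJ_\al$.}

Each $v\in\msV$ is killed by $X_{ir}$ for $r\gg0$. Indeed, this holds for $\mathbf 1$. Suppose that $vX_{kr}=0$ for all $k$ and all $r\ge N$. The extreme coefficients of $d_{ij}$ are nonzero, so \eqref{local} expresses $[X_{ir},X_{js}]$ through brackets $[X_{ir'},X_{js'}]$ with $r'+s'=r+s$ and $N\le s'<N+\deg d_{ij}$. For large $r$ these kill $v$, and so $vX_{js}X_{ir}=0$.

Let $\xi\in\msV_\al^*$ be homogeneous. By the above, $\xi(\mathbf 1X_{i_1}(z_1)\cdots X_{i_n}(z_n))$ lies in the field of iterated Laurent series for $|z_1|\ll\dots\ll|z_n|$. By \eqref{local}, its product with $\prod_{k<l}d(z_k,z_l)$ does not depend on the order of the currents. Any current may be placed first, so this product has no negative powers. Being homogeneous, it belongs to $\Lambda_\al$. Thus $\xi=\langle\,\cdot\,,F\rangle_0$ with $F\in\Lambda_\al/\prod d$.

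To bound the poles of $F$, write $X_i(y)=X_i^{\ge}(y)+X_i^{<}(y)$, where $X_i^{\ge}(y)$ contains the modes $r\ge0$. For $j\ne i$, the number $a_{ij}^{(r)}w^r$ is minus the $r$-th power sum of the roots of $D_{ij}(\,\cdot\,,w)$. Apply Lemma \ref{L:Garland} to the adjoint action of the elements $X^\pm_{ir},H_{ir}$ on $X_j[p]\in\mfs$, and then invert $w$. It shows that, for all $k\geq0$, the series
\[
D_{ij}(y,w)\ad(X_i^{\ge}(y))^k(X_j(w))
\]
contains no negative powers of $y$. Now expand $X_i(y)^p$ binomially in
\[\mathbf 1X_{j_1}(w_1)\cdots X_{j_l}(w_l)X_i(y)^p,\]
and commute each $X_i^{\ge}(y)$ to the left until it kills $\mathbf 1$. We see that no negative powers of $y$ remain after multiplying by $\prod_{j_k\ne i}D_{ij_k}(y,w_k)$. Hence $F\in\mcJ_\al$.

\smallskip
\noindent\textit{Step 2: $F_{\mbn,P}$ defines an element of $\msV_\al^*$ for every polynomial $P$.}

Enlarge $\Gamma$ by a vertex $\infty$ and an arrow $i\to\infty$ of weight $1$ for each $i\in I$. By Proposition \ref{P:cl}, $\mfs$ acts on the space $\mcV$ of the enlarged quiver. Choose $b$ larger than every $a$ occurring in $\mbn$, and let $f$ have the single non-trivial component $f_{\infty b}=u^{-N}$. Then $M^+_{ia}(f;z)=z^{-N}$ at $\hbar=0$, for all $i\in I$ and $a\le b$.

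At the point $f\prod_kT_k(z_k)$, the series $\tilde f_{ia}^{-1}$ is the monic polynomial whose roots are the variables in row $(i,a)$. We may therefore choose $\varphi$ so that its value at this point is $P$ when the rows occur with multiplicities $\mbn$, and zero otherwise. Formula \eqref{y-phi} becomes $(y\varphi)(f)=\langle y,\sigma^{-N}F_{\mbn,P}\rangle_0$. This vanishes whenever $y$ maps to zero in $U(\mfs^+)$. Since $N$ is arbitrary, $F_{\mbn,P}$ defines a functional on $U(\mfl)_\al$. Its expansion has no negative powers of $z_1$, so it kills $\mfn U(\mfl)$.

\smallskip
\noindent\textit{Step 3: an upper bound for $\mcJ_\al$.}

Order partitions lexicographically, and order the families $\la$ lexicographically with respect to an ordering of $I$. Let $\mcJ^\la\subset\mcJ_\al$ be the common kernel of the $\pi_\mu$ with $\mu>\la$. These submodules form a filtration with quotients $\pi_\la(\mcJ^\la)$. We claim that $\pi_\la(\mcJ^\la)\subset\Omega_\la\Lambda_\la$.

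Let $F\in\mcJ^\la$, and suppose that there are $\kappa$ arrows $i\to j$ of weight $m$. Applying Definition \ref{D:J} to the cluster $y_{is}$, and then to the cluster $y_{jt}$, we find that the pole of $\pi_\la F$ at $y_{is}=my_{jt}$ has order at most $\kappa m\la_{jt}$ and at most $\kappa\la_{is}$. This accounts for the denominator of $\Omega_\la$.

Next, specialize the first $s$ clusters of colour $i$ and all clusters of the other colours. Let $w$ be one of the remaining variables. Setting $w=y_{is}$ yields $\pi_\mu F$ for some $\mu>\la$, which is zero. By symmetry, the derivative in $w$ at $w=y_{is}$ is $(\la_{is}+1)^{-1}$ times the derivative of this zero function in $y_{is}$. Thus $(w-y_{is})^2$ divides the partial specialization, for each such $w$. This accounts for the numerator of $\Omega_\la$, and proves the claim.

\smallskip
\noindent\textit{Step 4: the bound is attained.}

Given $\la$, let $n_{ia}$ be the number of parts of $\la_i$ which are at least $a$. A term of $F_{\mbn,P}$ survives $\pi_\mu$ only if the variables of each cluster lie in distinct rows. This forces $\mu_i\le\la_i$ in the dominance order for all $i$. Hence $F_{\mbn,P}\in\mcJ^\la$. For $\mu=\la$, a cluster of size $p$ must occupy the rows $1,\dots,p$. There are $\min\{p,mp'\}$ integers $1\le a\le p$ with $\lceil a/m\rceil\le p'$, and therefore
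\[
\pi_\la F_{\mbn,P}=\Big(\prod_{i,s}\la_{is}!\Big)\,\Omega_\la\,\bar P,
\]
where $\bar P$ is obtained by putting in row $(i,a)$ the $y_{is}$ with $\la_{is}\ge a$. Taking differences of power sums of consecutive rows shows that the $\bar P$ exhaust $\Lambda_\la$.

It follows that $\pi_\la(\mcJ^\la)=\Omega_\la\Lambda_\la$ and that the $F_{\mbn,P}$ span $\mcJ_\al$. Steps 1 and 2 now give $\mcJ_\al=\msV_\al^*$.
\end{proof}

Set $\mcJ=\bigoplus_\al\mcJ_\al$. The product on $\mcJ[\sigma^{-1}]$ dual to the coproduct of $U(\mfl)$ is $F\cdot F'=\sum_{S\sqcup S'}F(z_S)F'(z_{S'})$.

\begin{corollary}\label{C:sep}
\leavevmode
\begin{enumerate}
\item The kernel of $\mcA^+\to U(\mfn)$ is the annihilator of $\mcJ[\sigma^{-1}]$.
\item Let $\al\ne0$. If a homogeneous $F\in\mcJ_\al[\sigma^{-1}]$ vanishes on $\mcA^+$, then it is a sum of products $F''\cdot F'$ of homogeneous elements, with $F'\in\mcJ_\beta$, $\beta\ne0$, and $F''\in\mcJ_{\al-\beta}[\sigma^{-1}]$.
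\end{enumerate}
\end{corollary}
\begin{proof}
By the theorem, $\sigma^{-N}\mcJ$ is the graded dual of $U(\mfl)/(\sigma^N\mfn)U(\mfl)$. The intersection of $(\sigma^N\mfn)U(\mfl)$ with $U(\mfn)$ is $(\sigma^N\mfn)U(\mfn)$, which lies in degrees at least $N$. This proves (1). Part (2) is Lemma \ref{L:ideal} for $\sigma^N\mfn\subset\mfn\subset\mfl$, with $N$ large.
\end{proof}

For a family of partitions $\la$, let $\mu_k(\la_i)$ be the multiplicity of $k$ in $\la_i$, and set
\[
E(\la)=\sum_{i}\sum_{s,t}\min\{\la_{is},\la_{it}\}-\sum_{e:i\to j}\sum_{s,t}\min\{\la_{is},m_e\la_{jt}\}.
\]

\begin{corollary}\label{C:Hilb}
In the ring $\mathbb{Q}(q)[\![e^{\al_i}]\!]_{i\in I}$ we have
\[
\sum_{\al,r}\dim U(\mfn)_{\al,r}\,e^\al q^r=\Bigg(\sum_\la\frac{q^{-E(\la)}\prod_ie^{|\la_i|\al_i}}{\prod_{i,k}\prod_{l=1}^{\mu_k(\la_i)}(1-q^{-l})}\Bigg)^{-1}.
\]
\end{corollary}
\begin{proof}
A function of degree $d$ in $\mcJ_\al$ pairs with vectors of degree $-d-|\al|$, and $\deg\Omega_\la+|\al|=E(\la)$. So the sum over $\la$ is the Hilbert series of $\msV$.

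The space $\sigma^{-1}\mfn_\al/\mfn_\al\subset\msV_\al$ has degrees bounded below, and is therefore finite-dimensional. Hence $\mfn_\al$ is free of finite rank over $\C[\sigma]$. Its Hilbert series is a rational function $h_\al(q)$, and that of $\mfl_\al/\mfn_\al$ is the expansion of $-h_\al(q)$ in $q^{-1}$. By the PBW theorem for Lie algebras, the series of $U(\mfn)$ and of $\msV$ are $\exp\big(\pm\sum_{\al,k}\frac1kh_\al(q^k)e^{k\al}\big)$.
\end{proof}

When all weights equal $1$, Hua's formula \cite{Hua} identifies $(1-q)h_\al(q)$ with the Kac polynomial of $\al$.

\subsection{Relations and torsion}

\begin{theorem}\label{T:H2}
If the support of $\al$ has at least three elements, then $H_2(\mfn)_\al=0$.
\end{theorem}
\begin{proof}
Write $\Lambda=\Lambda_\al$. Each $\Lambda_\la$ is a polynomial ring in at least three variables and is finite over $\Lambda$, so it has depth at least $3$. By Theorem \ref{T:dual}, $\Ext^k_\Lambda(\C,\mcJ_\al)=0$ for $k\le2$. Passing to graded duals, we obtain
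\begin{equation}\label{tor}
\Tor_k^\Lambda(\C,\msV_\al)=0\quad\forall\;k\le2.
\end{equation}

Let $C$ be the weight $\al$ part of the Chevalley-Eilenberg complex $\msV\ot\bigwedge^\bullet\mfl$. It is a bounded complex of $\Lambda$-modules, since the power sums act by derivations. By Shapiro's lemma, its homology is $H_\bullet(\mfn)_\al$.

For $k\ge1$, the term $C_k$ is a direct summand of a sum of modules $(\msV\ot\mfl^{\ot(k-1)})_{\al-\beta}\ot\mfl_\beta$ with $\beta\ne0$. On the groups $\Tor^\Lambda_\bullet(\C,-)$ of such a module, the ring $\Lambda_{\al-\beta}\ot\Lambda_\beta$ acts through the finite-dimensional graded quotient $\C\ot_\Lambda(\Lambda_{\al-\beta}\ot\Lambda_\beta)$. The element $\sigma\in\Lambda_\beta$ thus acts both nilpotently and invertibly, so these groups vanish.

Consequently, the homology of the derived tensor product $\C\ot^L_\Lambda C$ is that of $\C\ot_\Lambda^LC_0$. By \eqref{tor}, it vanishes in degrees $k\le2$. On the other hand, if $k$ is minimal with $H_k(\mfn)_\al\ne0$, then this homology in degree $k$ equals $\C\ot_\Lambda H_k(\mfn)_\al$. The latter is nonzero by the graded Nakayama lemma. Hence $k\ge3$.
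\end{proof}

\begin{proposition}\label{P:tau}
The ideal $\tau^+$ of $\mfs^+$ is generated by its components whose weights are supported on at most two vertices. If $\Gamma$ is uniform, then $\tau=0$.
\end{proposition}
\begin{proof}
The first assertion follows from Theorem \ref{T:H2} and the exact sequence
\[
H_2(\mfn)\to\tau^+/[\mfs^+,\tau^+]\to H_1(\mfs^+),
\]
since the weights of $H_1(\mfs^+)$ are simple roots.

Suppose now that $\Gamma$ is uniform. Assume first that it has at most two vertices $i,j$, and that all arrows go from $i$ to $j$ with weight $m$ (take $m=1$ if there are none). Then $\mfs$ has a derivation $\partial$ given by
\[
\partial X^\pm_{ir}=mrX^\pm_{i,r-1},\qquad \partial X^\pm_{jr}=rX^\pm_{j,r-1},
\]
and by the same formulas on $H_{ir}$ and $H_{jr}$. It is compatible with the derivation $\partial$ of $\Lambda_\al$ sending variables of colours $i$ and $j$ to $m$ and $1$, respectively. Hence it preserves $\tau^+_\al$, and the annihilator of $\tau^+_\al$ in $\Lambda_\al$ is stable under $\partial$. As $\tau_\al^+$ is finitely generated, this annihilator contains some $\sigma^N$. It therefore contains the nonzero constant $\partial^{N|\al|}\sigma^N$, so $\tau^+_\al=0$.

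For general uniform $\Gamma$, let $\al$ be supported on at most two vertices, and let $\Gamma'$ be the full subquiver on them. The quivers $\Gamma$ and $\Gamma'$ have the same $\mcJ_\al$, and hence the same $\mfn_\al$ by Corollary \ref{C:sep}(1). The composite of the surjections $\mfs^+(\Gamma')_\al\to\mfs^+_\al\to\mfn_\al$ is thus injective, so $\tau_\al^+=0$. The first assertion gives $\tau^+=0$, and $\tau^-=0$ by symmetry.
\end{proof}

\section{The Poincar\'e-Birkhoff-Witt Theorem}\label{S:PBW}

\subsection{Leading terms}

For a nonzero $G\in\mcW_\al[\sigma^{-1}]$, let $G^\tp$ be the top homogeneous component of $G$ divided by $\prod_{k<l}d(z_k,z_l)$. Set $\ord G=-\deg G^\tp-|\al|$. For homogeneous $y\in\mcA_\al^+$, a comparison of \eqref{pair} with \eqref{pair0} gives
\begin{equation}\label{lead}
\langle y,G\rangle=\begin{cases}0&\text{if }\deg y<\ord G,\\ \langle y,G^\tp\rangle_0&\text{if }\deg y=\ord G.\end{cases}
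\end{equation}

\begin{lemma}\label{L:top}
The functions $G^\tp$ with $G\in\mcW_\al\setminus\{0\}$ are exactly the nonzero homogeneous elements of $\mcJ_\al$. The same holds after inverting $\sigma$.
\end{lemma}
\begin{proof}
By Theorem \ref{T:dual}, a homogeneous $F\in\mcJ_\al$ is a sum of functions $F_{\mbn,P}$ of its degree, with $P$ homogeneous. The corresponding sum $G$ of the $G_{\mbn,P}$ lies in $\mcW_\al$ by Lemma \ref{L:corr}, and $G^\tp=F$.

Conversely, let $G\in\mcW_\al$. Set $p$ variables of colour $i$ equal to $y,y-1,\dots,y-p+1$, and let $w$ be a variable of another colour $j$. By \eqref{W1} and \eqref{W2}, the result is divisible by
\begin{align*}
&\ell_e(y-k,w)-\tfrac{m_e}2&&\text{for } e:i\to j\text{ and } 0\le k<p-m_e,\\
&\ell_e(w,y-k)-\tfrac{m_e}2&&\text{for } e:j\to i\text{ and } 1\le k<p.
\end{align*}
These linear forms are pairwise non-proportional, by the assumption on the $c_e$, so their product divides the result. Passing to the component of degree $\deg G$, we see what remains of the denominator of $G^\tp$ when $p$ variables of colour $i$ equal $y$. It is at most $(y-m_ew)^{m_e}$ for each $e:i\to j$, and at most $w-m_ey$ for each $e:j\to i$. Thus $G^\tp\in\mcJ_\al$.
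\end{proof}

\begin{proposition}\label{P:half}
The associated graded ideal $\gr\mcI^+$ is the kernel of $\mcA^+\to U(\mfn)$.
\end{proposition}
\begin{proof}
Fix $\al\ne0$. The \emph{initial form} of a nonzero functional on $\mcA^+_\al$ is its restriction to the lowest degree in which it does not vanish. The graded pieces of $\mcA_\al^+$ are finite-dimensional, so $\gr\mcI^+_\al$ is the common kernel of the initial forms of the functionals $\langle\,\cdot\,,G\rangle$. By Corollary \ref{C:sep}(1), it suffices to show that these initial forms are exactly the nonzero functionals $\langle\,\cdot\,,F\rangle_0$ with $F\in\mcJ_\al[\sigma^{-1}]$ homogeneous. Each of the latter is an initial form, by Lemma \ref{L:top} and \eqref{lead}.

For the converse, we first observe that
\begin{equation}\label{kill}
\langle\mcA^+,G''*G'\rangle=0\quad\text{for } G''\in\mcW[\sigma^{-1}]\text{ and } G'\in\mcW_\beta,\ \beta\ne0.
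\end{equation}
Indeed, consider a term of $(G''*G')/\prod_{k<l}\zeta(z_k,z_l)$, and let $z_l$ be the first variable assigned to $G'$. All the factors $\zeta(z_k,z_l)$ with $k<l$ cancel. The expansion of this term therefore has no negative powers of $z_l$, and contributes nothing to \eqref{pair}.

Now suppose that $\langle\,\cdot\,,G\rangle$ has an initial form in degree $r$. By \eqref{lead}, $\ord G\le r$. We may assume that $\ord G$ is maximal among the elements of $\mcW_\al[\sigma^{-1}]$ defining the same functional. If $\ord G=r$, then the initial form is $\langle\,\cdot\,,G^\tp\rangle_0$, as required.

If $\ord G<r$, then \eqref{lead} shows that $G^\tp$ vanishes on $\mcA^+$. Corollary \ref{C:sep}(2) gives $G^\tp=\sum F''\cdot F'$. Lift $F'$ to $G'\in\mcW_\beta$ and $F''$ to $G''$ by Lemma \ref{L:top}. The element $G-\sum G''*G'$ lies in $\mcW_\al[\sigma^{-1}]$ by Lemma \ref{L:shuffle}, defines the same functional by \eqref{kill}, and has larger order. This is a contradiction.
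\end{proof}

\subsection{Statement and proof of the main result}

Let $\bar x^\pm_{ir}$ and $\bar h_{ir}$ denote the classes of the generators in $\mbF_r/\mbF_{r-1}\subset\gr Y(\Gamma)$.

\begin{theorem}\label{T:PBW}
Let $\mbA$ be any generalized Cartan matrix, and let $\Gamma$ be any weighted quiver with matrix $\mbA$.
\begin{enumerate}
\item The torsion $\tau$ is an ideal of $\mfs$, and the assignment $X^\pm_{ir}\mapsto\bar x^\pm_{ir}$, $H_{ir}\mapsto\bar h_{ir}$ induces an isomorphism of graded algebras
\[U(\mfs/\tau)\xrightarrow{\ \sim\ }\gr Y(\Gamma).\]
\item The subalgebra $\mbF_0\subset Y(\Gamma)$ is isomorphic to $U(\mfg)$.
\item The Drinfeld-Serre relations hold in $Y(\Gamma)$, and the ideals $\mcI^\pm$ are generated by elements involving at most two vertices.
\item If $\Gamma$ is uniform, then $Y(\Gamma)$ is defined by \eqref{Y:hx}, \eqref{Y:xx} and the Drinfeld-Serre relations alone, and $\gr Y(\Gamma)\cong U(\mfs)$.
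\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Propositions \ref{P:tri} and \ref{P:half}, multiplication gives an isomorphism of vector spaces
\begin{equation}\label{gr-tri}
U(\mfs^-/\tau^-)\ot\mcH\ot U(\mfs^+/\tau^+)\cong\gr Y(\Gamma),
\end{equation}
in which each factor is a subalgebra. In particular, \eqref{s:2} and \eqref{s:3} hold in $\gr Y(\Gamma)$. The relations \eqref{s:1} are the leading terms of \eqref{Y:hx} and \eqref{Y:xx}, by \eqref{g-exp}. We thus have a Lie algebra morphism $\mfs\to\gr Y(\Gamma)$. By \eqref{gr-tri}, its kernel is $\tau$ and the $H_{ir}$ are linearly independent. Comparing \eqref{gr-tri} with the PBW theorem for $\mfs/\tau$ proves (1).

(2) We must show that the degree zero part $\tau_0\subset\mfg$ of $\tau$ vanishes. It is a $Q$-graded ideal meeting the span of the $h_i$ trivially. The same is true of its preimage in the Chevalley-Serre algebra of any principal submatrix of $\mbA$ of size at most two. Such a submatrix is symmetrizable, so the preimage is zero by the Gabber-Kac theorem \cite{GK}. Hence $\tau_0$ has no component supported on at most two vertices, and $\tau_0=0$ by Proposition \ref{P:tau}.

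(3) By \eqref{s:1}--\eqref{s:3}, $\ad(X^\pm_{i0})$ is locally nilpotent on $U(\mfs)$. As $\ad(x^\pm_{i0})$ preserves the filtration, it is locally nilpotent on $Y(\Gamma)$ by (1). For $j\ne i$, the element $x^\pm_{js}$ is killed by $\ad(x^\mp_{i0})$ and has weight $\pm a_{ij}$ under $\ad(h_{i0})$. The representation theory of $\mfsl_2$ gives $\ad(x^\pm_{i0})^{1-a_{ij}}(x^\pm_{js})=0$. By Proposition \ref{P:tri}, this expression lies in $\mcI^\pm$. Multiplying it by symmetric polynomials yields \eqref{DS:serre}.

The $X_{ir}$ form a basis of $H_1(\mfn)$, so a minimal space of generators of the kernel of $\mcA^+\to U(\mfn)$ is isomorphic to $H_2(\mfn)$. By Theorem \ref{T:H2} and Proposition \ref{P:half}, $\gr\mcI^+$ is generated in weights supported on at most two vertices. Lifts of these generators generate $\mcI^+$.

(4) Let $Y'$ be the quotient of $\wt Y$ by the Drinfeld-Serre relations. Their leading terms imply \eqref{s:2} and \eqref{s:3}. For $i=j$, this uses the fact that $[X^\pm_{i,r+1},X^\pm_{is}]=[X^\pm_{ir},X^\pm_{i,s+1}]$ makes $[X^\pm_{ir},X^\pm_{is}]$ symmetric in $r,s$, hence zero. Together with (3), this gives surjections
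\[
U(\mfs)\to\gr Y'\to\gr Y(\Gamma).
\]
Their composite is an isomorphism by (1) and Proposition \ref{P:tau}. Hence so is $Y'\to Y(\Gamma)$.
\end{proof}

It follows that the Rees algebra $\bigoplus_k\hbar^k\mbF_k$ of $Y(\Gamma)$ is a flat graded deformation of $U(\mfs/\tau)$ over $\C[\hbar]$, and that Corollary \ref{C:Hilb} gives the Hilbert series of each half of $\gr Y(\Gamma)$.

We end with an application to representations. Let $\boldsymbol\la=(\la_i(u))_{i\in I}$, with $\la_i(u)\in1+u^{-1}\C[\![u^{-1}]\!]$. By Proposition \ref{P:tri}, there is a nonzero $Q$-graded Verma module generated by a vector $v$ with $x^+_{ir}v=0$ and $\psi_i(u)v=\la_i(u)v$. Let $L(\boldsymbol\la)=\bigoplus_{\al\in Q_+}L_{-\al}$ be its quotient by the largest proper graded submodule. We call $L(\boldsymbol\la)$ \emph{integrable} if the $L_{-\al}$ are finite-dimensional and the $x^\pm_{i0}$ act locally nilpotently.

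\begin{corollary}\label{C:int}
$L(\boldsymbol\la)$ is integrable if and only if there are monic polynomials $P_i$ such that $\la_i(u)=P_i(u+1)/P_i(u)$ for all $i\in I$.
\end{corollary}
\begin{proof}
Given Theorem \ref{T:PBW}, the argument from the symmetrizable case applies (see \cite{GTL}). The subspace $\bigoplus_kL_{-k\al_i}$ is the irreducible $Y(\mfsl_2)$-module of highest weight $\la_i(u)$. By \cite{Dr}, it is finite-dimensional exactly when $\la_i(u)$ has the stated form. This proves necessity.

Conversely, if these subspaces are finite-dimensional, then $x^-_{i0}$ is nilpotent on $v$. Since $\ad(x^-_{i0})$ is locally nilpotent on $Y(\Gamma)$, the element $x^-_{i0}$ is locally nilpotent on $L(\boldsymbol\la)$; for $x^+_{i0}$ this is clear.

We prove that $\dim L_{-\al}<\infty$ by induction on $|\al|$, the case $|\al|\le1$ being known. Choose $N$ such that each $L_{-\al+\al_i}$ is spanned by vectors $x^-_{js}v'$ with $s\le N$. Let $d\ge1$ bound the degrees of the $d_{ij}$. For $r\ge d$, the relation \eqref{DS-} expresses $x^-_{ir}x^-_{js}$ through products $x^-_{ir'}x^-_{js'}$ with $r'<r$ and products $x^-_{js'}x^-_{ir'}$ with $s'\le s+d$. By induction on $r$, the space $L_{-\al}$ is spanned by the $x^-_{js}L_{-\al+\al_j}$ with $s\le N+d$.
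\end{proof}

\appendix
\section{}\label{app}

The first lemma is a form of Garland's identity; see \cite{Ga} and \cite[Lem.\ 1.3]{CP}. Write $e_r,h_r,f_r$ for the standard basis of $\mfsl_2[t]$.

\begin{lemma}\label{L:Garland}
Let $v$ be a vector in an $\mfsl_2[t]$-module such that $e_0^{M+1}v=0$ and $f_rv=0$ for all $r\geq 0$. Then, for each $k\ge0$, the series
\[
z^M\Big(\sum_{r\ge0}e_rz^{-r-1}\Big)^k\exp\Big(\sum_{r\ge1}\frac{h_r}{r}z^{-r}\Big)v
\]
contains no negative powers of $z$.
\end{lemma}
\begin{proof}
The identity
\[
e^{-af_1}e^{ue_0}=\exp\Big(\sum_{r\ge0}e_ra^ru^{r+1}\Big)\exp\Big(\sum_{r\ge1}\frac{h_r}ra^ru^r\Big)\exp\Big(-\sum_{r\ge0}f_{r+1}a^{r+1}u^r\Big)
\]
is the Gauss decomposition of the matrix $\left(\begin{smallmatrix}1&u\\-at&1-aut\end{smallmatrix}\right)$. By the Campbell-Hausdorff formula, it also holds in $U(\mfsl_2[t])[\![a,u]\!]$. Applied to $v$, the left-hand side has degree at most $M$ in $u$. Collect the terms in which the exponent of $u$ exceeds that of $a$ by $k$, and put $a=1$ and $u=z^{-1}$.
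\end{proof}

\begin{lemma}\label{L:ideal}
Let $\mathfrak a\subset\mathfrak b\subset\mathfrak c$ be Lie algebras graded by $(Q_+\setminus\{0\})\times\Z$, and suppose that $U(\mathfrak c)/\mathfrak aU(\mathfrak c)$ has finite-dimensional graded pieces. In its graded dual algebra, the annihilator of $U(\mathfrak b)$ is the ideal generated by the elements of nonzero weight of the graded dual of $U(\mathfrak c)/\mathfrak bU(\mathfrak c)$.
\end{lemma}
\begin{proof}
Choose an ordered homogeneous basis of $\mathfrak c$ consisting of a basis of $\mathfrak a$, followed by a set $B_1$ completing it to a basis of $\mathfrak b$, followed by a set $B_2$. The ordered monomials in divided powers of elements of $B_1\cup B_2$ form a basis of $U(\mathfrak c)/\mathfrak aU(\mathfrak c)$. This identifies its graded dual with the polynomial algebra $\C[B_1^*\cup B_2^*]$. The graded dual of $U(\mathfrak c)/\mathfrak bU(\mathfrak c)$ is the subalgebra $\C[B_2^*]$, and the annihilator of $U(\mathfrak b)$ is the ideal generated by $B_2^*$.
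\end{proof}

\begin{thebibliography}{GNW}

\bibitem[Be]{Be} G. Bergman, \emph{The diamond lemma for ring theory}, Adv. Math. \textbf{29} (1978), 178--218.

\bibitem[CP]{CP} V. Chari, A. Pressley, \emph{Weyl modules for classical and quantum affine algebras}, Represent. Theory \textbf{5} (2001), 191--223.

\bibitem[CSY]{CSY} H. Chen, Y. Su, Y. Yang, \emph{Generators and defining relations for nonsymmetrizable Kac-Moody algebras}, arXiv:2612.20953.

\bibitem[DM]{DM} V. Dotsenko, S. Mozgovoy, \emph{DT invariants from vertex algebras}, arXiv:2108.10338.

\bibitem[Dr]{Dr} V. Drinfeld, \emph{A new realization of Yangians and quantized affine algebras}, Soviet Math. Dokl. \textbf{36} (1988), 212--216.

\bibitem[En]{En} B. Enriquez, \emph{On correlation functions of Drinfeld currents and shuffle algebras}, Transform. Groups \textbf{5} (2000), 111--120.

\bibitem[Fa]{Fa} X. Fang, \emph{Non-symmetrizable quantum groups: defining ideals and specialization}, Publ. Res. Inst. Math. Sci. \textbf{50} (2014), 663--694.

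\bibitem[FS]{FS} B. Feigin, A. Stoyanovsky, \emph{Quasi-particles models for the representations of Lie algebras and geometry of flag manifold}, arXiv:hep-th/9308079.

\bibitem[FT]{FT} M. Finkelberg, A. Tsymbaliuk, \emph{Shifted quantum affine algebras: integral forms in type $A$}, with appendices by A. Tsymbaliuk and A. Weekes, arXiv:1811.12137.

\bibitem[FrKa]{FrKa} I. Frenkel, V. Kac, \emph{Basic representations of affine Lie algebras and dual resonance models}, Invent. Math. \textbf{62} (1980), 23--66.

\bibitem[GK]{GK} O. Gabber, V. Kac, \emph{On defining relations of certain infinite-dimensional Lie algebras}, Bull. Amer. Math. Soc. \textbf{5} (1981), 185--189.

\bibitem[Ga]{Ga} H. Garland, \emph{The arithmetic theory of loop algebras}, J. Algebra \textbf{53} (1978), 480--551.

\bibitem[GTL]{GTL} S. Gautam, V. Toledano Laredo, \emph{Yangians, quantum loop algebras, and abelian difference equations}, J. Amer. Math. Soc. \textbf{29} (2016), 775--824.

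\bibitem[Gu]{Gu} N. Guay, \emph{Affine Yangians and deformed double current algebras in type A}, Adv. Math. \textbf{211} (2007), 436--484.

\bibitem[GNW]{GNW} N. Guay, H. Nakajima, C. Wendlandt, \emph{Coproduct for Yangians of affine Kac-Moody algebras}, Adv. Math. \textbf{338} (2018), 865--911.

\bibitem[GRW]{GRW} N. Guay, V. Regelskis, C. Wendlandt, \emph{Vertex representations for Yangians of Kac-Moody algebras}, J. \'Ec. polytech. Math. \textbf{6} (2019), 665--706.

\bibitem[Hua]{Hua} J. Hua, \emph{Counting representations of quivers over finite fields}, J. Algebra \textbf{226} (2000), 1011--1033.

\bibitem[Io]{Io} K. Iohara, \emph{Bosonic representations of Yangian double $DY_\hbar(\mfg)$ with $\mfg=\mathfrak{gl}_N,\mfsl_N$}, J. Phys. A \textbf{29} (1996), 4593--4621.

\bibitem[JN]{JN} S. Jindal, A. Negu\c{t}, \emph{The loop-nilpotent cohomological Hall algebra}, arXiv:2607.23544.

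\bibitem[Ku]{Ku} S. Kumar, \emph{Kac-Moody groups, their flag varieties and representation theory}, Progr. Math. \textbf{204}, Birkh\"auser, 2002.

\bibitem[Le]{Le} S. Levendorskii, \emph{On PBW bases for Yangians}, Lett. Math. Phys. \textbf{27} (1993), 37--42.

\bibitem[MW]{MW} D. Muthiah, A. Weekes, \emph{Coulomb branches, quantized zastavas, Kac polynomials, and shuffle algebras}, arXiv:2607.24711.

\bibitem[NW]{NW} H. Nakajima, A. Weekes, \emph{Coulomb branches of quiver gauge theories with symmetrizers}, arXiv:1907.06552.

\bibitem[Ne]{Ne} A. Negu\c{t}, \emph{Quantum loop groups for arbitrary quivers}, arXiv:2209.09089.

\bibitem[YZ1]{YZ1} Y. Yang, G. Zhao, \emph{The PBW theorem for the affine Yangians}, arXiv:1804.04375.

\bibitem[YZ2]{YZ2} Y. Yang, G. Zhao, \emph{The cohomological Hall algebras of a preprojective algebra with symmetrizer}, arXiv:1911.02689.

\end{thebibliography}

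\end{document}
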